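\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\dx}{\,\mathrm{d}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Support Points and Nonexpansive Maps]{Support Points of Cones and Nussbaum's Denjoy--Wolff Conjectures in Ordered Banach Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a self-map of the interior of the positive cone in an ordered Banach space which is nonexpansive for Thompson's or for Hilbert's metric. We show that if the cluster points of its orbits lie on the boundary of the cone, then a single non-zero positive functional annihilates all of them. The dimension is arbitrary, and neither the map nor its orbits need any compactness. This proves the two Denjoy--Wolff conjectures that Nussbaum posed for cones in Banach spaces. We also disprove, on a three-dimensional cone, a conjecture of Lemmens, Lins, Nussbaum and Wortel on the growth of orbits.

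The main argument resembles one of Gl\"uck and Weber from linear semigroup theory: support points of the cone are studied on a part of the dynamics at infinity where time is reversible.
\end{abstract}

\subjclass[2020]{Primary 47H09; Secondary 46B40, 47H07}
\keywords{Ordered Banach space, support point, almost interior point, Thompson's metric, Hilbert's metric, Denjoy--Wolff theorem}

\maketitle

\section{Introduction}

Let $X\neq\{0\}$ be a real Banach space, ordered by a closed cone $X_+$ with $X_+\cap(-X_+)=\{0\}$, and suppose that the interior $D$ of $X_+$ is non-empty. For $x\in X$ and $y\in D$ put $M(x/y):=\inf\{\lambda\ge0:\,x\le\lambda y\}$. \emph{Thompson's metric} and \emph{Hilbert's metric} on $D$ are given by
\begin{align*}
d_T(x,y)&:=\log\max\{M(x/y),M(y/x)\},\\
d_H(x,y)&:=\log\big(M(x/y)M(y/x)\big).
\end{align*}
The latter is a pseudometric which vanishes precisely on pairs of proportional vectors. A map $f:D\to D$ is \emph{nonexpansive} if it does not increase the distance in question. Order-preserving maps that are homogeneous of degree one are nonexpansive for both distances, which explains their role in nonlinear Perron--Frobenius theory \cite{LN}.

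The \emph{limit set} $\Omega_T(f)$ consists of the norm cluster points of all orbits $(f^nz)$, $z\in D$. For Hilbert's metric only rays matter. So we let $\Omega_H(f)$ consist of all non-zero norm cluster points of sequences $(\lambda_nf^nz)$ with $z\in D$ and $\lambda_n>0$; this covers every way of normalising the orbits.

\subsection{Nussbaum's conjectures and support points}
If a nonexpansive map has no fixed point and satisfies mild compactness conditions, then its limit set lies in the boundary $\partial X_+$. Nussbaum conjectured in 2007 that even the convex hull of the limit set lies in $\partial X_+$; see \cite[Conjecture~4.21]{Nu} for Hilbert's metric and \cite[Conjecture~4.23]{Nu} for Thompson's metric. Each boundary point is a support point of the cone, so it is annihilated by a non-zero positive functional. The difficulty is to find one functional for all cluster points.

Theorems~\ref{thm:thompson} and~\ref{thm:hilbert} provide such a functional under the sole, and necessary, assumption that the limit set lies in $\partial X_+$. Corollary~\ref{cor:conjectures} gives the resulting statement for fixed point free maps. Theorem~\ref{thm:example} refutes a conjecture from \cite{LLNW} by showing that the norm of an orbit can oscillate between bounded and arbitrarily large values.

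Our main argument resembles the convergence proof of Gl\"uck and Weber \cite[Theorem~4.1]{GW} for strongly positive linear semigroups. They pass to a part at infinity on which the semigroup acts as a group. There, the property of being an almost interior point can be moved backwards as well as forwards in time, and this is played off against the existence of support points. Their tools, the Jacobs--de Leeuw--Glicksberg decomposition and the Bishop--Phelps theorem, are not used here, but we too pass to a reversible part at infinity. Our reversible part is a minimal set of the time shift at infinity. Each of its elements carries a sublinear functional, and a given positive vector is annihilated by all of these functionals or by none. We choose a minimal set that annihilates a maximal set of cluster points. A new inequality for quadrilaterals, Proposition~\ref{prop:quadrilateral}, then lets us compare it with a second minimal set.

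\subsection{Earlier work on the long-term behaviour of nonexpansive maps}
The closest results are those of Lemmens, Lins, Nussbaum and Wortel \cite{LLNW}. They proved the conjecture for Thompson's metric under the extra assumption that some orbit is relatively compact. For Hilbert's metric they treated order-preserving homogeneous maps of spectral radius $1$ with an orbit that is relatively compact or tends to infinity in norm, under further compactness assumptions in infinite dimensions. For general Hilbert nonexpansive maps the limit set was known to lie in a star-shaped part of the boundary. This is due to Karlsson and Noskov \cite{KN} and, in Banach spaces under compactness assumptions, to Nussbaum \cite{Nu}.

The finite-dimensional case of the conjecture for Hilbert's metric was posed independently by Karlsson; see \cite{Ka14}. It was proved for strictly convex domains by Beardon \cite{Be} and for polytopes by Lins \cite{Li}, and a variant for resolvents is in \cite{HW}. Theorem~\ref{thm:hilbert} includes the finite-dimensional case. Our concern, however, is the Banach space setting, where faces need not be closed, chains of faces need not terminate, and normalised orbits need not be relatively compact.

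We borrow several further techniques: the record time argument of Karlsson \cite{Ka01}, the splitting of horofunctions into a Funk and a reverse Funk part \cite{Wa,LLNW}, and the integration of horofunctions against an invariant measure \cite{KL}.

\subsection*{Preliminaries}
The symbols $X$ and $D$ keep the above meaning throughout. We write $\bbN_0=\{0,1,\dots\}$ and $a^+=\max\{a,0\}$. The cone is \emph{normal} if order intervals are norm bounded; this is assumed only in Corollary~\ref{cor:conjectures}. Measures on compact Hausdorff spaces are Radon probability measures.

\section{Gauges and quadrilaterals in ordered Banach spaces}

\subsection{Interior points and gauges}
Fix $u\in D$. If $z_n\to w$ in norm, then $-\varepsilon_nu\le z_n-w\le\varepsilon_nu$ for suitable numbers $\varepsilon_n\to0$ \cite[Proposition~2.11]{GW}. A vector $w\in X_+\setminus D$ is not an almost interior point, that is, $\langle x',w\rangle=0$ for some non-zero positive functional $x'$ \cite[Corollary~2.8]{GW}. Every such functional satisfies $\langle x',u\rangle>0$.

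For $y\in D$ the map $M(\cdot/y)$ is monotone, sublinear and continuous. We often use that
\[
x\le M(x/y)\,y,\qquad M(x/z)\le M(x/y)M(y/z)\qquad(x\in X,\ y,z\in D).
\]

\begin{definition}
A \emph{gauge} is a monotone sublinear map $P:X\to[0,\infty)$ with $P(u)=1$.
\end{definition}

For instance, $M(\cdot/y)/M(u/y)$ is a gauge for each $y\in D$.

\begin{proposition}\label{prop:gauges}
The set of gauges is compact for pointwise convergence. For each gauge $P$ there is a positive functional $x'\in X'$ with $\langle x',u\rangle=1$ and $x'\le P$.
\end{proposition}
\begin{proof}
All gauges lie between $0$ and $M(\cdot/u)$, so the first assertion follows from Tychonoff's theorem. The Hahn--Banach theorem extends $tu\mapsto t$ to a linear map $x'\le P$. It is continuous since $x'\le M(\cdot/u)$, and positive since $P$ vanishes on $-X_+$.
\end{proof}

\subsection{An inequality for quadrilaterals}
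In this subsection $d=d_H$. A nonexpansive map controls the symmetric part $d$ of $\log M$. We need some control of the antisymmetric part
\[
\theta(z,w):=\log M(z/w)-\log M(w/z)
\]
as well. For $x,y,w_1,w_2\in D$ set
\begin{align*}
\Lambda(x,y;w_1,w_2)&:=\theta(y,w_2)-\theta(x,w_2)-\theta(y,w_1)+\theta(x,w_1),\\
\Phi(x,y;w_1,w_2)&:=|\Lambda(x,y;w_1,w_2)|+\sum_{i=1}^2\big(d(x,w_i)+d(y,w_i)\big).
\end{align*}
Neither quantity changes if an argument is multiplied by a positive scalar.

\begin{proposition}\label{prop:quadrilateral}
Let $x,y,w_1,w_2\in D$ satisfy
\begin{equation}\label{eq:thin}
M(w_j/w_i)\le\tfrac14e^{-4d(x,y)}\,M(w_j/x)M(x/w_i)\qquad\text{for all }i,j\in\{1,2\}.
\end{equation}
Then every $d_H$-nonexpansive map $g:D\to D$ satisfies
\[
\Phi(gx,gy;gw_1,gw_2)\le\Phi(x,y;w_1,w_2)+9.
\]
\end{proposition}
\begin{proof}
We first show that, for arbitrary $x,y,w_1,w_2,z,z'\in D$ and $\{i,j\}=\{1,2\}$,
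\begin{equation}\label{eq:tree}
\tfrac12\Phi(x,y;w_1,w_2)\le d(x,z)+d(z,w_i)+d(z,z')+d(y,z')+d(z',w_j).
\end{equation}
By definition, the left-hand side is the larger of
\[
\log\big(M(x/w_1)M(w_1/y)M(y/w_2)M(w_2/x)\big)
\]
and the same expression with $w_1$ and $w_2$ interchanged. The closed walk
\[
x,\ z,\ w_i,\ z,\ z',\ y,\ z',\ w_j,\ z',\ z,\ x
\]
and its reversal visit the four points in these two cyclic orders. Both walks traverse each of the five edges in \eqref{eq:tree} once in each direction. Hence \eqref{eq:tree} follows from the submultiplicativity of $M$.

The right-hand side of \eqref{eq:tree} does not increase when $g$ is applied to all six points. As $8\log3<9$, it therefore suffices to choose $z,z',i,j$ such that this right-hand side is at most $\frac12\Phi(x,y;w_1,w_2)+4\log3$.

Put
\[
\alpha_i:=\log\frac{M(y/w_i)}{M(x/w_i)},\quad\beta_i:=\log\frac{M(w_i/x)}{M(w_i/y)},\quad a:=\alpha_2-\alpha_1,\quad b:=\beta_2-\beta_1.
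\]
Then $\Lambda(x,y;w_1,w_2)=a+b$ and $d(y,w_i)-d(x,w_i)=\alpha_i-\beta_i$. The numbers $\alpha_i,\beta_i$ lie in $[-\log M(x/y),\log M(y/x)]$. We rescale $y$ so that $\alpha_1+\alpha_2=0$. Then $M(x/y)$ and $M(y/x)$ lie between $1$ and $\Delta:=e^{d(x,y)}$. Let
\[
\rho:=\tfrac12\max\{|a|,|b|\},\qquad t:=2\Delta^2,\qquad t':=te^{-(\beta_1+\beta_2)/2}\in[2\Delta,2\Delta^3],
\]
and define
\[
z:=x+e^{-\rho}y+t\sum_{j=1}^2\frac{w_j}{M(w_j/x)},\qquad
z':=e^{-\rho}x+y+t'\sum_{j=1}^2\frac{w_j}{M(w_j/y)}.
\]
The ratios of corresponding coefficients in $z'$ and $z$ are $e^{-\rho}$, $e^{\rho}$, $e^{-b/2}$ and $e^{b/2}$. Thus
\begin{equation}\label{eq:middle}
d(z,z')\le2\rho=\tfrac12|a+b|+\tfrac12|a-b|.
\end{equation}
Moreover, $x\le z\le3tx$ and $y\le z'\le3t'y$, and
\[
M(w_i/z)\le M(w_i/x)/t,\qquad M(w_i/z')\le M(w_i/y)/t'.
\]
Note that $|\alpha_i|\le\rho$ and $M(w_j/x)M(x/w_i)\le\Delta\,M(w_j/y)M(y/w_i)$. So sublinearity and \eqref{eq:thin} give
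\begin{align*}
M(z/w_i)&\le\Big(2+\frac{t}{2\Delta^4}\Big)M(x/w_i)\le3M(x/w_i),\\
M(z'/w_i)&\le\Big(2+\frac{t'}{2\Delta^3}\Big)M(y/w_i)\le3M(y/w_i).
\end{align*}
Consequently, for $i=1,2$,
\begin{equation}\label{eq:legs}
\begin{aligned}
d(x,z)+d(z,w_i)&\le d(x,w_i)+2\log3,\\
d(y,z')+d(z',w_i)&\le d(y,w_i)+2\log3.
\end{aligned}
\end{equation}
The sums $d(x,w_1)+d(y,w_2)$ and $d(x,w_2)+d(y,w_1)$ differ by $a-b$. So the smaller one equals $\frac12\big(\Phi(x,y;w_1,w_2)-|a+b|-|a-b|\big)$. We choose $i,j$ according to the smaller sum and add \eqref{eq:middle} and \eqref{eq:legs}. This yields the required bound.
\end{proof}

\section{The reversible dynamics at infinity}

Let $\bbN^*$ be the compact Hausdorff space of free ultrafilters on $\bbN_0$; the sets $\{r:\,U\in r\}$ with $U\subseteq\bbN_0$ form a base of its topology. For a bounded real sequence $(a_n)$, the limit $\lim_{n\to r}a_n$ depends continuously on $r$. The time shift is not invertible on $\bbN_0$, but it is invertible on $\bbN^*$. Indeed, the formula
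\[
\lim_{n\to r+j}a_n=\lim_{n\to r}a_{n+j}\qquad(j\in\bbZ)
\]
defines an action of $\bbZ$ by homeomorphisms.

A \emph{minimal set} is a minimal non-empty closed invariant subset of $\bbN^*$. By Zorn's lemma, each non-empty closed invariant set contains one. In a minimal set every orbit is dense. We also recall that each homeomorphism of a non-empty compact Hausdorff space has an invariant measure (Krylov--Bogolyubov). The following observation resembles a step in \cite{GW}.

\begin{proposition}\label{prop:all-or-nothing}
Let $(a_n)$ be a bounded sequence in $[0,\infty)$ such that $C^{-1}a_n\le a_{n+1}\le Ca_n$ for some $C\ge1$ and all $n$. On each minimal set, the function $r\mapsto\lim_{n\to r}a_n$ either vanishes identically or has a strictly positive minimum.
\end{proposition}
\begin{proof}
The function is continuous, and its zero set is closed and invariant.
\end{proof}

The next two results are known, see \cite{Pe} and \cite{Ka01}, respectively. We include their short proofs.

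\begin{proposition}\label{prop:peres}
Let $T$ be a homeomorphism of a compact Hausdorff space $L$ with an invariant measure $\mu$. Let $F:L\to\bbR$ be continuous with $\int F\dx\mu\le0$. Then there is $s\in L$ such that $\sum_{i=0}^{k-1}F(T^is)\le0$ for all $k\ge1$.
\end{proposition}
\begin{proof}
Otherwise, compactness gives $N$ and $\varepsilon>0$ such that, for each $s$, one of the first $N$ sums exceeds $\varepsilon$. Concatenating such blocks we get
\[
\sum_{i=0}^{k-1}F(T^is)\ge\varepsilon(k/N-1)-N\norm{F}_\infty
\]
for all $s$ and $k$. Integration gives a contradiction for large $k$.
\end{proof}

\begin{proposition}\label{prop:records}
Let $(x_n)$ be an orbit of a nonexpansive map on a pseudometric space and put $d_n:=d(x_0,x_n)$. Then $\tau:=\lim d_n/n$ exists. If $\tau>0$, there are infinitely many $n$ such that
\begin{equation}\label{eq:records}
d(x_k,x_n)\le d_n-\tau k/2\qquad\text{for all }k\le n.
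\end{equation}
\end{proposition}
\begin{proof}
The limit exists since $(d_n)$ is subadditive. If $\tau>0$, then $d_n-\tau n/2$ tends to infinity, so it exceeds all its earlier values for infinitely many $n$. For such $n$ we have $d(x_k,x_n)\le d_{n-k}\le d_n-\tau k/2$.
\end{proof}

\section{Limit Sets for Thompson's Metric}

For Thompson's metric, one cluster point on the boundary already governs all orbits.

\begin{theorem}\label{thm:thompson}
Let $f:D\to D$ be nonexpansive for $d_T$, and suppose that $\Omega_T(f)$ contains a boundary point of $X_+$. Then there is a non-zero positive functional $x'\in X'$ such that $\langle x',f^nz\rangle\to0$ for every $z\in D$. In particular, $x'$ vanishes on $\Omega_T(f)$.
\end{theorem}

In \cite[Theorem~1.3 and Section~3]{LLNW} a relatively compact orbit is required. Theorem~\ref{thm:example} below shows that this requirement excludes maps with non-empty limit set even in dimension three.

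\begin{proof}[Proof of Theorem~\ref{thm:thompson}]
Choose $u\in D$ such that $x_n:=f^nu$ converges to a point $w\in\partial X_+$ along an infinite set $S$. Let $d_n$ and $\tau$ be as in Proposition~\ref{prop:records}. Since $f^kz\le e^{d_T(z,u)}x_k$, Proposition~\ref{prop:gauges} reduces the theorem to finding a gauge $P$ with $P(x_k)\to0$.

Along $S$ we have $M(x_n/u)\le B$ for some constant $B$, and $\pm(x_n-w)\le\varepsilon_nu$ with $\varepsilon_n\to0$. Also $M(u/x_n)\to\infty$ along $S$, since a non-zero positive functional annihilates $w$. Consider the gauges $P_n:=M(\cdot/x_n)/M(u/x_n)$.

First let $\tau>0$. Fix $k\in S$ with $\tau k/2>\log B$. If $n\ge k$ satisfies \eqref{eq:records}, then
\[
\log M(x_n/u)\le d_T(x_n,x_k)+\log B<d_n,
\]
and hence $d_n=\log M(u/x_n)$. So $P_n(x_l)\le e^{-\tau l/2}$ for all $l\le n$. Any cluster point of these gauges has the desired property.

Now let $\tau=0$. Choose $r\in\bbN^*$ with $S\in r$ and define monotone sublinear maps
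\[
R_j(z):=\lim_{n\to r}\frac{M(z/x_{n-j})}{M(u/x_n)}\qquad(j\in\bbN_0,\ z\in X).
\]
Then $R_0$ is a gauge, and $R_j\le e^{d_j}R_0$ because $d_T(x_{n-j},x_n)\le d_j$. For $n\in S$ we have $P_n(w)\le M(u/x_n)^{-1}+\varepsilon_n$. Thus $R_j(w)=0$ for all $j$.

Fix $z\in D$ and $j$. Along $S$, the numbers $M(x_{n-j}/z)$ stay bounded while $M(z/x_{n-j})\to\infty$. So for large $n\in S$,
\[
M(fz/x_{n-j+1})\le e^{d_T(z,x_{n-j})}=M(z/x_{n-j}).
\]
It follows that $R_j(fz)\le R_{j+1}(z)$ for all $j\in\bbN_0$.

As $d_j/j\to0$, the series $N_\lambda:=\sum_{j\ge0}\lambda^jR_j$ converges pointwise for $0<\lambda<1$. It satisfies $N_\lambda(w)=0$ and $N_\lambda(fz)\le\lambda^{-1}N_\lambda(z)$. Let $P$ be a cluster point of the gauges $N_\lambda/N_\lambda(u)$ as $\lambda\uparrow1$. Then $P(w)=0$ and $P(fz)\le P(z)$ for $z\in D$. Hence $(P(x_k))$ is non-increasing, and $P(x_k)\le\varepsilon_k$ for $k\in S$. So $P(x_k)\to0$.
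\end{proof}

In finite dimensions, the \emph{spectral radius} of an order-preserving homogeneous map $f:D\to D$ is $\lim\norm{f^nu}^{1/n}$, for any $u\in D$. Lemmens, Lins, Nussbaum and Wortel conjectured that, if this number is $1$, no orbit is both unbounded and has a cluster point in $\partial X_+$ \cite[paragraphs following Theorem~1.2]{LLNW}. They proved this for polyhedral cones. The following counterexample thus has the least possible dimension.

\begin{theorem}\label{thm:example}
Let $X$ be the space of real symmetric $2\times2$ matrices, ordered by the positive semidefinite cone. There is an order-preserving homogeneous map $f:D\to D$ with spectral radius $1$ and without fixed points such that the orbit of the identity matrix $I$ is unbounded and has the cluster point $\operatorname{diag}(2,0)$.
\end{theorem}
\begin{proof}
Let $\psi(s):=\sin\log\log(e+s^2)$. By convexity, $(e+s^2)\log(e+s^2)\ge e+2s^2$. Hence
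\begin{equation}\label{eq:psi}
|\psi'(s)|\le\frac{2|s|}{1+2s^2}\le\frac1{\sqrt{1+s^2}}.
\end{equation}
Define a smooth homogeneous map $g$ on $D$ by
\[
g\begin{pmatrix}a&b\\b&c\end{pmatrix}:=\begin{pmatrix}a&\sqrt{a^2+b^2}\\ \sqrt{a^2+b^2}&c+a+a\psi(b/a)^2\end{pmatrix}.
\]
It increases the determinant by $a^2\psi(b/a)^2$, so it maps $D$ into $D$. The off-diagonal entry shows that it has no fixed point.

We claim that $g$ is order-preserving. Write $s=b/a$. The derivative of $g$ in the direction $\left(\begin{smallmatrix}1&s+t\\s+t&(s+t)^2\end{smallmatrix}\right)$, where $t\in\bbR$, has the diagonal entries
\[
1\qquad\text{and}\qquad(s+t)^2+1+\psi(s)^2+2t\psi(s)\psi'(s),
\]
and the off-diagonal entry $\sqrt{1+s^2}+ts/\sqrt{1+s^2}$. Its determinant is
\[
\big(\psi(s)+t\psi'(s)\big)^2+t^2\Big(\frac1{1+s^2}-\psi'(s)^2\Big),
\]
which is non-negative by \eqref{eq:psi}. These directions generate $X_+$ as a closed convex cone. So the derivative of $g$ is a positive operator at each point, and the claim follows by integration along segments.

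Matrix inversion reverses the order. Hence $f(x):=g(x^{-1})^{-1}$ is order-preserving, homogeneous and fixed point free. With $\sigma_n:=1+\sum_{k<n}\sin^2\log\log(e+k)$, induction gives
\[
g^nI=\begin{pmatrix}1&\sqrt n\\ \sqrt n&n+\sigma_n\end{pmatrix},\qquad
f^nI=\frac1{\sigma_n}\begin{pmatrix}n+\sigma_n&-\sqrt n\\-\sqrt n&1\end{pmatrix}.
\]
The trace of $f^nI$ lies in $[1,n+2]$, so the spectral radius is $1$.

For each $\varepsilon>0$, the difference $\log\log(e+n)-\log\log(e+k)$ tends to $0$ uniformly in $\varepsilon n\le k\le n$. Therefore $\sigma_n/n-\sin^2\log\log(e+n)\to0$, and both $0$ and $1$ are cluster points of $(\sigma_n/n)$. Along subsequences of the first kind, $\norm{f^nI}\to\infty$. Along those of the second kind, $f^nI\to\operatorname{diag}(2,0)$.
\end{proof}

\section{Limit Sets for Hilbert's Metric}

We now come to the principal result.

\begin{theorem}\label{thm:hilbert}
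Let $f:D\to D$ be nonexpansive for $d_H$, and suppose that $\Omega_H(f)\subseteq\partial X_+$. Then there is a non-zero positive functional $x'\in X'$ that vanishes on $\Omega_H(f)$. In particular, the closed convex hull of $\Omega_H(f)$ is contained in $\partial X_+$.
\end{theorem}

The map need not preserve the order, the cone need not be normal, and nothing is assumed to be compact.

\begin{proof}[Proof of Theorem~\ref{thm:hilbert}]
Write $d=d_H$ and fix $u\in D$. Since $f$ maps rays into rays, we may rescale its values so that $M(fz/u)=1$ for all $z$. Let $\Omega$ be the set of all $w\in\Omega_H(f)$ with $M(w/u)=1$. Each $w\in\Omega$ is a cluster point of an orbit of the rescaled map. By Proposition~\ref{prop:gauges} it suffices to find a gauge that vanishes on $\Omega$. \emph{We assume that there is none} and derive a contradiction.

Put $x_n:=f^nu$, $d_n:=d(u,x_n)=\log M(u/x_n)$ and $K:=e^{d_1}$. If $x,y\in D$ and $M(x/u)=M(y/u)=1$, then
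\begin{equation}\label{eq:normalised}
1\le M(x/y)\le e^{d(x,y)}.
\end{equation}
In particular, $K^{-1}x_n\le x_{n+1}\le Kx_n$. Define
\[
P_n(z):=\frac{M(z/x_n)}{M(u/x_n)}\quad(z\in X),\qquad Q_n(z):=M(x_n/z)\quad(z\in D).
\]
Passing from $n$ to $n+1$ changes $P_n$ by a factor in $[K^{-2},K^2]$ and $Q_n$ by a factor in $[K^{-1},K]$. We have $P_n(x_n)=e^{-d_n}$ and
\begin{equation}\label{eq:PQ}
P_n(x_k)\le1\le Q_n(x_k),\qquad\log\big(P_n(x_k)Q_n(x_k)\big)=d(x_k,x_n)-d_n.
\end{equation}
For $r\in\bbN^*$ let $P_r$ and $Q_r$ be the pointwise limits along $r$. Each $P_r$ is a gauge. For $z\in D$, the numbers $\log P_r(z)$ and $\log Q_r(z)$ are finite and continuous in $r$.

Let $w\in\Omega$ be the limit of $f^nz$ along an infinite set $S_w$, and put $\kappa:=e^{d(u,z)}$. By \eqref{eq:normalised} there are numbers $\varepsilon_n\to0$ such that
\begin{equation}\label{eq:cluster}
x_n\le\kappa(w+\varepsilon_nu),\qquad w\le\kappa x_n+\varepsilon_nu\qquad(n\in S_w).
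\end{equation}
The rest of the proof has five steps:
\begin{enumerate}[\upshape (1)]
\item the escape rate is zero;
\item choice of two minimal sets $L_1$ and $L_2$;
\item times close to $L_1$ and $L_2$ give quadrilaterals as in \eqref{eq:thin};
\item a recursive inequality on $L_1\times L_2$;
\item the contradiction.
\end{enumerate}

\smallskip
\emph{Step} (1). Suppose that $\tau=\lim d_n/n>0$. By Proposition~\ref{prop:records} and \eqref{eq:PQ} there is $r$ with $P_r(x_k)\le e^{-\tau k/2}$ for all $k$. Then $P_r$ vanishes on $\Omega$ by \eqref{eq:cluster}, contrary to our assumption. So $\tau=0$.

Define continuous functions on $\bbN^*$ by
\[
c(r):=\lim_{n\to r}(d_{n+1}-d_n),\qquad\delta_k(r):=\lim_{n\to r}\big(d_n-d(x_k,x_{n+k})\big).
\]
As $f$ is nonexpansive, $0=\delta_0\le\delta_1\le\dots$. From \eqref{eq:PQ} we obtain
\begin{equation}\label{eq:cocycle}
\log P_{r+k}(x_k)+\log Q_{r+k}(x_k)+\delta_k(r)=-\sum_{i=0}^{k-1}c(r+i).
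\end{equation}
The right-hand side has modulus at most $d_k$. Since $\tau=0$, the integral of $c$ against every invariant measure is therefore zero.

Let $L$ be a minimal set. We apply Proposition~\ref{prop:peres} to $Tr=r-1$ and $F(r)=-c(r-1)$, and use \eqref{eq:cocycle} with $r-k$ in place of $r$. This gives a point $r_L\in L$ such that
\begin{equation}\label{eq:wolff}
P_{r_L}(x_k)\,Q_{r_L}(x_k)\le1\qquad\text{for all }k.
\end{equation}

\smallskip
\emph{Step} (2). For $w\in\Omega$ the set $A_w:=\{r\in\bbN^*:\,P_r(w)=0\}$ is closed and invariant. It is also non-empty. Indeed, a non-zero positive functional annihilates the boundary point $w$, so \eqref{eq:cluster} gives $M(u/x_n)\to\infty$ along $S_w$. Hence $P_n(w)\le\kappa e^{-d_n}+\varepsilon_n\to0$ along $S_w$.

For a minimal set $L$ put $Z(L):=\{w\in\Omega:\,L\subseteq A_w\}$. By Proposition~\ref{prop:all-or-nothing},
\begin{equation}\label{eq:dichotomy}
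\min_{r\in L}P_r(w)>0\qquad\text{for every }w\in\Omega\setminus Z(L).
\end{equation}
Consider a chain of sets $Z(L)$, ordered by inclusion. The corresponding sets $\bigcap_{w\in Z(L)}A_w$ are nested, closed, invariant and non-empty. So their intersection contains a minimal set $L'$, and $Z(L')$ is an upper bound of the chain. By Zorn's lemma there is a minimal set $L_1$ for which $Z(L_1)$ is maximal.

By our assumption there is $y_1\in\Omega\setminus Z(L_1)$. Choose a minimal set $L_2\subseteq A_{y_1}$ and, again by our assumption, $y_2\in\Omega\setminus Z(L_2)$. Since $y_1\in Z(L_2)$, maximality implies
\begin{equation}\label{eq:maximal}
Z(L_1)\not\subseteq Z(L_2).
\end{equation}
Let $S_i$ be $S_{y_i}$ with sufficiently many initial elements removed. By \eqref{eq:cluster} and \eqref{eq:dichotomy} there is $C_0\ge0$ such that
\begin{gather}
\log P_r(x_m)\ge-C_0\qquad(r\in L_i,\ m\in S_i,\ i=1,2),\label{eq:high}\\
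\max_{r\in L_2}P_r(x_m)\to0\qquad\text{as }m\to\infty\text{ in }S_1.\label{eq:low}
\end{gather}
Let $\mu_i$ be any invariant measure on $L_i$. We integrate \eqref{eq:cocycle} for $k=m\in S_i$. Both $\log Q_r(x_m)$ and $\delta_m$ are non-negative, and $\delta_k$ increases with $k$. Hence
\begin{equation}\label{eq:means}
\int\log Q_r(x_m)\dx\mu_i(r)\le C_0\quad(m\in S_i),\qquad\int\delta_k\dx\mu_i\le C_0\quad(k\in\bbN_0).
\end{equation}

\smallskip
\emph{Step} (3). We prove the following assertion.
\begin{itemize}
\item[$(*)$] Let $r_1\in L_1$, $r_2\in L_2$, $U_1\in r_1$, $U_2\in r_2$ and $\eta>0$. Then there are $n_1\in U_1$ and $n_2\in U_2$ with $P_{n_i}(x_{n_j})<\eta$ for all $i,j\in\{1,2\}$.
\end{itemize}
The sets $Z(L_1)$ and $Z(L_2)$ are non-empty, and $P_n(w)\ge e^{-d_n}$ for $w\in\Omega$. Thus
\begin{equation}\label{eq:diagonal}
\lim_{n\to r}P_n(x_n)=0\qquad(r\in L_1\cup L_2).
\end{equation}
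Next we show that
\begin{equation}\label{eq:cross}
\lim_{n\to r'}P_r(x_n)=0\qquad(r\in L_1,\ r'\in L_2).
\end{equation}
Suppose this fails for some $r$ and $r'$. Then $\gamma:=\lim_{n\to r_{L_2}}P_r(x_n)>0$ by Proposition~\ref{prop:all-or-nothing}. From $x_n\le Q_n(x_k)x_k$ we get $\gamma\le Q_{r_{L_2}}(x_k)P_r(x_k)$. So \eqref{eq:wolff} yields
\[
\gamma P_{r_{L_2}}(x_k)\le P_r(x_k)\qquad\text{for all }k.
\]
If $w\in Z(L_1)$, the right-hand side tends to $0$ along $S_w$ by \eqref{eq:cluster}. Then $P_{r_{L_2}}(w)=0$, again by \eqref{eq:cluster}, and $w\in Z(L_2)$ by \eqref{eq:dichotomy}. This contradicts \eqref{eq:maximal} and proves \eqref{eq:cross}.

Now let the data in $(*)$ be given. The orbit of $r_{L_1}$ is dense in $L_1$, so $U_1\in r:=r_{L_1}+j$ for some $j\in\bbZ$. By \eqref{eq:wolff} and \eqref{eq:high},
\[
Q_r(x_m)<B:=2K^{|j|}e^{C_0}\qquad\text{for all }m\in S_1.
\]
By \eqref{eq:low} we can fix $m\in S_1$ with $P_{r_2}(x_m)<\eta/B$. Using \eqref{eq:diagonal} and \eqref{eq:cross}, choose first $n_2\in U_2$ and then $n_1\in U_1$ such that
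\begin{align*}
P_{n_2}(x_m)&<\eta/B,&P_r(x_{n_2})&<\eta,&P_{n_2}(x_{n_2})&<\eta,\\
Q_{n_1}(x_m)&<B,&P_{n_1}(x_{n_2})&<\eta,&P_{n_1}(x_{n_1})&<\eta.
\end{align*}
Then also $P_{n_2}(x_{n_1})\le Q_{n_1}(x_m)P_{n_2}(x_m)<\eta$, which proves $(*)$.

\smallskip
\emph{Step} (4). For $s=(r_1,r_2)\in L_1\times L_2$ write $s+j:=(r_1+j,r_2+j)$ and
\[
\delta_k(s):=\delta_k(r_1)+\delta_k(r_2),\qquad
\Lambda_k(s):=\log\frac{P_{r_2}(x_k)}{Q_{r_2}(x_k)}-\log\frac{P_{r_1}(x_k)}{Q_{r_1}(x_k)}.
\]
The comparisons between consecutive terms of $(x_n)$, $(P_n)$ and $(Q_n)$ give
\begin{equation}\label{eq:steps}
\Lambda_0=0,\qquad|\Lambda_{k+1}(s+1)-\Lambda_k(s)|\le10d_1.
\end{equation}

Fix $s$ and $k,l,j\in\bbN_0$. Since $\log(P_n(z)/Q_n(z))=\theta(z,x_n)-d_n$, the number $\Lambda(x_k,x_l;x_{n_1},x_{n_2})$ tends to $\Lambda_l(s)-\Lambda_k(s)$ as $n_1\to r_1$ and $n_2\to r_2$. This convergence is joint, because the number is a sum of a function of $n_1$ and a function of $n_2$. Furthermore, for $i,i'\in\{1,2\}$,
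\begin{align*}
M(x_{n_{i'}}/x_{n_i})&=P_{n_i}(x_{n_{i'}})\,M(x_{n_{i'}}/u)M(u/x_{n_i})\\
&\le P_{n_i}(x_{n_{i'}})\,e^{d_k}M(x_{n_{i'}}/x_k)M(x_k/x_{n_i}).
\end{align*}
So by $(*)$, any sets $U_1\in r_1$ and $U_2\in r_2$ contain times $n_1$ and $n_2$ for which $x_k,x_l,x_{n_1},x_{n_2}$ satisfy \eqref{eq:thin}. We apply Proposition~\ref{prop:quadrilateral} with $g=f^j$ and pass to the limit. The result is
\begin{equation}\label{eq:twopoint}
\begin{aligned}
|\Lambda_{l+j}(s+j)-\Lambda_{k+j}(s+j)|\le{}&|\Lambda_l(s)-\Lambda_k(s)|+9\\
&+(\delta_{k+j}-\delta_k)(s-k)+(\delta_{l+j}-\delta_l)(s-l).
\end{aligned}
\end{equation}

We turn this into a one-sided estimate. Fix $s$ and $\ell,m\in\bbN_0$, and put
\[
h(j):=\Lambda_{\ell+j}(s+\ell+j)-\Lambda_j(s+\ell+j)\qquad(0\le j\le m).
\]
With $C_1:=20d_1+9$ we claim that
\begin{equation}\label{eq:onesided}
h(m)\le h(0)^++\delta_m(s+\ell)+\delta_{\ell+m}(s)-\delta_\ell(s)+C_1.
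\end{equation}
This is clear if $h(m)\le0$. Otherwise let $j$ be the first index with $h(j)>0$. Then $|h(j)|\le h(0)^++20d_1$ by \eqref{eq:steps}. Now use \eqref{eq:twopoint} with $(s+\ell+j,\,j,\,\ell+j,\,m-j)$ in place of $(s,k,l,j)$. Since $\delta_j\ge0$ and $\delta_{\ell+j}\ge\delta_\ell$, this gives \eqref{eq:onesided}.

Set $V_\ell(s):=\Lambda_\ell(s+\ell)-\delta_\ell(s)$. As $h(0)^+-\delta_\ell(s)\le V_\ell(s)^+$, we arrive at
\begin{equation}\label{eq:recursion}
V_{\ell+m}(s)\le V_\ell(s)^++\Lambda_m(s+\ell+m)+\delta_m(s+\ell)+C_1.
\end{equation}

\smallskip
\emph{Step} (5). Let $\mu$ be a measure on $L_1\times L_2$ that is invariant under $s\mapsto s+1$. Its marginals satisfy \eqref{eq:means}. Put $R:=8C_0+C_1+2$. By \eqref{eq:low} there is $m\in S_1$, $m\ge1$, with $\log P_r(x_m)\le-R$ for all $r\in L_2$. Define
\[
E(s):=C_0+C_1+\log Q_{r_1+m}(x_m)+\delta_m(s).
\]
Then $\int E\dx\mu\le4C_0+C_1$. By \eqref{eq:PQ} and \eqref{eq:high} we have $\Lambda_m(s)\le-R+C_0+\log Q_{r_1}(x_m)$. So \eqref{eq:recursion} becomes
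\[
V_{\ell+m}(s)\le V_\ell(s)^++E(s+\ell)-R.
\]
Choose $n\in S_2$ so large that $n=\ell_0+Nm$ with $0\le\ell_0<m$ and $N\ge1+10md_1$. Then $V_{\ell_0}^+\le N$ by \eqref{eq:steps}. Iterating the last inequality, we obtain
\begin{equation}\label{eq:upper}
V_n(s)\le\max_{1\le k\le N}\sum_{i=1}^k\big(E(s+n-im)-R+1\big)\qquad\text{for all }s.
\end{equation}
On the other hand, since $n\in S_2$, it follows from \eqref{eq:PQ} and \eqref{eq:high} that
\begin{equation}\label{eq:lower}
V_n(s)\ge-G(s),\qquad\text{where }G(s):=C_0+\log Q_{r_2+n}(x_n)+\delta_n(s).
\end{equation}
Here $G\ge0$ and $\int G\dx\mu\le4C_0$.

By the choice of $R$, the continuous function $F(s):=G(s)+E(s+n-m)-R+2$ satisfies $\int F\dx\mu\le0$. We apply Proposition~\ref{prop:peres} with $Ts=s-m$ and use $G\ge0$. This gives a point $s$ such that
\[
G(s)+\sum_{i=1}^k\big(E(s+n-im)-R+1\big)\le-k\qquad\text{for all }k\ge1.
\]
Together with \eqref{eq:upper} we get $V_n(s)\le-G(s)-1$, which contradicts \eqref{eq:lower}.
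\end{proof}

We finish with Nussbaum's conjectures for fixed point free maps. Assumption~(b) below is called the \emph{fixed point property} in \cite{LLNW}. The argument that keeps the limit set out of $D$ is known \cite{Nu,LLNW}.

\begin{corollary}\label{cor:conjectures}
Let $X_+$ be normal. Let $(Y,d)$ be either $(D,d_T)$ or $(\Sigma,d_H)$, where $\Sigma=\{x\in D:\,\langle x_0',x\rangle=1\}$ for a non-zero positive functional $x_0'$. Let $f:Y\to Y$ be nonexpansive and without fixed points. Assume the following:
\begin{enumerate}[\upshape (a)]
\item There is an orbit whose $d$-bounded subsets are relatively compact in $X$.
\item The map $f$ has a fixed point in each non-empty, closed, convex and $d$-bounded subset of $Y$ which it leaves invariant.
\end{enumerate}
Then a non-zero positive functional vanishes on the limit set of $f$, and so the closed convex hull of the limit set lies in $\partial X_+$. Both assumptions hold if $f$ maps $d$-bounded sets to relatively compact sets.
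\end{corollary}
\begin{proof}
Since the cone is normal, $d$ induces the norm topology on $Y$ \cite[Section~2]{LN}. Closed $d$-balls are convex and closed in $X$.

Suppose that the limit set meets $D$. Then some orbit, and hence every orbit, has a $d$-bounded subsequence. Ca\l ka's theorem \cite{Ca} states that, in a metric space whose bounded sets are totally bounded, an orbit of a nonexpansive self-map is bounded as soon as it has a bounded subsequence. We apply it to the orbit $(x_n)$ from~(a), regarded as a metric space, and find that this orbit has finite diameter $R$. The set
\[
\{y\in Y:\,\limsup\nolimits_nd(y,x_n)\le R\}
\]
is non-empty, closed, convex, $d$-bounded and invariant. By~(b) it contains a fixed point, which is impossible.

So the limit set lies in $\partial X_+$. If it is empty, there is nothing to prove. Otherwise we apply Theorem~\ref{thm:thompson} or Theorem~\ref{thm:hilbert}; in the second case $f$ is extended to $D$ as a map that is constant on rays.

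Finally, let $f$ map $d$-bounded sets to relatively compact sets. Then (b) follows from Schauder's fixed point theorem. Assumption~(a) holds because the predecessors of the points in a $d$-bounded part of an orbit again form a $d$-bounded set.
\end{proof}

\end{document}
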